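\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}

\newtheorem{theorem}{Theorem}

\def\m{{\operatorname{m}}}
\def\End{{\operatorname{End}}}
\def\GL{{\operatorname{GL}}}
\def\gr{{\operatorname{gr}}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\fh{\mathfrak{h}}
\def\fm{\mathfrak{m}}

\begin{document}

\title{Mahler measure and Hodge generic fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove an analogue of Hilbert's irreducibility theorem for Hodge structures: in any family of varieties over an open subset of affine space, defined over a number field, almost all fibers with integer parameters are Hodge generic. There is a similar result for de Rham--Betti classes. In particular, the Hodge conjecture and the Mumford--Tate conjecture hold for $100\%$ of the hypersurfaces over $\Q$ of any given degree and dimension. The same method proves a conjecture of Guillera and Rogers on Mahler measures, for rational parameters and up to any fixed degree.
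\end{abstract}

\maketitle

\section{Introduction}

This paper shows that unexpected relations between periods are rare. Our starting point is the Mahler measure
\begin{equation*}
m(\alpha):=\m\left(\alpha+x+\frac1x+y+\frac1y\right),
\end{equation*}
where $\m(P)$ is the mean of $\log|P|$ on the unit torus. Boyd conjectured many formulas for these numbers \cite{Bo}, among them $m(8)=4m(2)$ and $m(16)=11m(1)$. Guillera and Rogers found an elementary proof of the second identity \cite{GR}, in response to a challenge of Kontsevich and Zagier \cite{KZ}. Both identities say that the ratio
\begin{equation}\label{ratio}
s=\frac{m(4/r)}{m(4r)}
\end{equation}
is rational for a special value of $r$. Guillera and Rogers end their paper with a conjecture, to the effect that $s$ is transcendental for almost all algebraic $r$.

The same question can be asked in any family of varieties. The most important relations between periods are those imposed by Hodge classes. A fiber is called \emph{Hodge generic} if its Mumford--Tate group is as large as that of a very general fiber, so that no tensor construction on its cohomology has an extra Hodge class. The other fibers lie over a countable union of proper subvarieties. Since there are only countably many rational points, this says nothing about varieties over $\Q$.

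The corresponding problem for Galois representations is solved by Hilbert's irreducibility theorem \cite[\S10.6]{Se}. The solution carries over to motivated cycles \cite{An3}, and to Hodge classes on abelian varieties, by Deligne's theorem \cite{De}. It does not apply to arbitrary Hodge classes, because the Galois group is not known to preserve them. Baldi, Binyamini and Urbanik recently proved that Hodge generic points with algebraic coordinates are dense \cite{BBU}. Under additional hypotheses, they also produced points where the period conjecture holds up to a given degree. Theirs is the closest earlier work that we know. It belongs to the $G$-function method of Siegel, Bombieri \cite{Bom} and Andr\'e \cite{An1}, which traditionally treats points very close to a fixed base point.

We prove that almost every \emph{integer} point is Hodge generic. Throughout the paper, a statement holds for \emph{almost all} $a\in\Z^\nu$ if there is a $c>0$ such that
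\begin{equation}\label{almost all}
\#\{a\in\Z^\nu:\ |a|\le B,\ \text{the statement fails at }a\}=O(B^{\nu-c}),
\end{equation}
where $|a|$ is the maximum norm. Passing to homogeneous coordinates gives the same results for rational points ordered by height.

In Section \ref{section: G} we show that at almost all integer points, every relation of bounded degree between periods survives analytic continuation. As a first application, the ratio \eqref{ratio} is almost never algebraic of a given degree. We do not prove that it is transcendental.

In Section \ref{section: Hodge} we show that for Hodge classes the restriction on the degree disappears. Our main result, Theorem \ref{theorem hodge}, covers all families of mixed Hodge structures of geometric origin, with no hypothesis on the monodromy or on the degenerations. Theorem \ref{theorem drb} is the analogue for the classes in Grothendieck's period conjecture. In Theorem \ref{theorem hypersurfaces} we deduce the Hodge and Mumford--Tate conjectures for almost all hypersurfaces over $\Q$. We finish with a short discussion of what remains open.

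%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{An application of the $G$-function method}\label{section: G}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first recall the arithmetic condition on which the method depends. Let $K\subset\C$ be a number field, let $\Delta\in\Z[t_1,\dots,t_\nu]$ be nonzero, and let $U$ be the open set $\Delta\ne0$. Consider an integrable system
\begin{equation}\label{system}
\frac{\partial y}{\partial t_j}=A_j\,y,\qquad A_j\in M_n\big(K[t,1/\Delta]\big),\qquad 1\le j\le\nu.
\end{equation}
Let $Y_a$ be the fundamental matrix of solutions with $Y_a(a)=I$. Our hypothesis is the following.

\begin{itemize}
\item[(G)] There is an $e\ge1$ such that, for all $a\in\Z^\nu$ with $\Delta(a)\ne0$ and all $k\ge1$, the Taylor coefficients of $Y_a$ at $a$ of total order at most $k$ have a common denominator not exceeding $(2+|a|)^{ek}$.
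\end{itemize}

Define $A_\beta$ by $\partial^\beta y=A_\beta y$, so that the Taylor coefficients are $A_\beta(a)/\beta!$. \emph{Galochkin's condition} says that, after $\Delta$ is replaced by a power, there are positive integers $d_k\le C^k$ such that $d_k\Delta^kA_\beta/\beta!$ has entries in $\mathcal O_K[t]$ whenever $|\beta|\le k$. This clearly implies (G).

\begin{theorem}\label{theorem relations}
Suppose that \eqref{system} satisfies \textup{(G)}. Let $\Omega\subset U(\R)$ be semialgebraic, let $\varphi$ be a solution on a neighborhood of $\Omega$, and fix $\delta\ge1$. The following is true for almost all $a\in\Z^\nu$. If $a\in\Omega$, and if $R\in K[y_1,\dots,y_n]$ has degree at most $\delta$ and vanishes at $\varphi(a)$, then $R$ vanishes at $\psi(a)$ for every analytic continuation $\psi$ of $\varphi$ in $U(\C)$.
\end{theorem}

The initial values of $\varphi$ are arbitrary complex numbers, and the coefficients of $R$ are not bounded in any way. Both points matter in the applications.

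Like D\"orge's proof of Hilbert's theorem \cite{Do}, our proof shows that a short interval contains few exceptional integers. The required estimate is Theorem \ref{theorem window}. Its proof combines a Wronskian argument, in the style of Shidlovsky's lemma at several points \cite{BB}, with a variant of Laurent's interpolation determinants \cite{La}. The first step is a Harder--Narasimhan argument.

\begin{theorem}\label{theorem window}
Let $L\ge1$, $Q\ge1$ and $\varrho\ge4L$. Suppose that $A\in M_n(\Q(u))$ has no pole in the disc $|u|\le\varrho$, and that $\varphi$ solves $y'=Ay$ there. Let $u_1,\dots,u_N$ be distinct integers in $[0,L]$, and let $Y_i$ be the fundamental matrix with $Y_i(u_i)=I$. Assume that for each $i$:
\begin{enumerate}
\item for every $k\ge1$, the Taylor coefficients of $Y_i$ at $u_i$ of order at most $k$ have a common denominator not exceeding $Q^k$;
\item there is a subspace $H_i\subset\C^n$, defined over $\Q$, such that $\varphi(u_i)\in H_i$, but $\psi(u_i)\notin H_i$ for some analytic continuation $\psi$ of $\varphi$.
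\end{enumerate}
Then
\begin{equation}\label{window inequality}
\varrho\le\left(2L\,Q^{1/N}\right)^{16n^3}.
\end{equation}
\end{theorem}

\begin{proof}
Let $\mathcal S$ be the space of solutions on the disc, and let $\mathcal S_i$ be the subspace where $y(u_i)\in H_i$. Put $\nabla=d/du-A$. A $\nabla$-stable $\C(u)$-subspace $\mathcal V\subset\C(u)^n$ is cut out by linear equations over $\C(u)$. The solutions which satisfy these equations form a subspace $S\subset\mathcal S$, with $\dim_\C S=\dim_{\C(u)}\mathcal V$, and $S$ is stable under analytic continuation. Among all such pairs $(\mathcal V,S)$, choose one which maximizes
\begin{equation}\label{slope}
\sum_{i=1}^N\dim(S\cap\mathcal S_i)-\lambda\dim S,\qquad \lambda:=N\left(1-\frac3{4n}\right).
\end{equation}
Then $\varphi\notin S$. Indeed, if $\varphi\in S$, then $S$ contains all continuations of $\varphi$, so it lies in none of the $\mathcal S_i$. The quantity \eqref{slope} is then at most $N(\dim S-1)-\lambda\dim S$. This is negative, while $S=0$ gives zero.

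Let $T$ tend to infinity through multiples of $4n$, and put
\begin{equation*}
D=NT\left(1-\frac1{2n}\right),\qquad D_1=NT\left(1-\frac1{4n}\right).
\end{equation*}
Implied constants may depend on all of the data except $T$. Let $\mathcal X$ be the space of arrays $x=(x_{i,k})$, with $1\le i\le N$, $0\le k<T$ and $x_{i,k}\in H_i$. Given $x$, set $y_{i,k}=Y_ix_{i,k}\in\mathcal S_i$. Let $P_x\in\C(u)^n$ be the sum over $i$ of the principal part at $u_i$ of
\begin{equation*}
\sum_{k=0}^{T-1}\frac{y_{i,k}(u)}{(u-u_i)^{k+1}}.
\end{equation*}
Define a linear map $\mathcal E:\mathcal X\to\C^{nD}$ by
\begin{equation*}
\mathcal E(x)=\left(\sum_{i=1}^N\operatorname{Res}_{u=u_i}u^lP_x(u)\right)_{0\le l<D}.
\end{equation*}

We claim that for large $T$,
\begin{equation}\label{zero estimate}
\mathcal E(x)=0\quad\Longrightarrow\quad y_{i,k}\in S\ \text{ for all $i$ and $k$.}
\end{equation}
Suppose that $\mathcal E(x)=0$. This means that $P_x=O(u^{-D-1})$ at infinity. Let $\mathcal V'$ be the smallest $\nabla$-stable subspace containing $\mathcal V$ and $P_x$, let $S'\supset S$ be its space of solutions, and put $h=\dim S'/S$. Expressing $P_x$ in a basis of solutions, we may regard it as a meromorphic function $p$ from the disc to $\mathcal S$. In these coordinates $\nabla$ is ordinary differentiation, and $p$ takes values in $S'$. The principal part of $p$ at $u_i$ is $\sum_k y_{i,k}(u-u_i)^{-k-1}$, where now the $y_{i,k}$ are constant vectors. Therefore $y_{i,k}\in S'\cap\mathcal S_i$, and it is enough to show that $h=0$.

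Assume that $h>0$. If $\sigma$ is a fixed generator of the top exterior power of $\mathcal V$, then
\begin{equation*}
\omega=\sigma\wedge P_x\wedge\nabla P_x\wedge\dots\wedge\nabla^{h-1}P_x
\end{equation*}
is a nonzero vector of rational functions. It vanishes at infinity to order at least $hD-O(1)$, and its finite poles away from the $u_i$ have total order $O(1)$. Its order at $u_i$ differs by $O(1)$ from that of the Wronskian of the image of $p$ in $S'/S$. The principal part of this image lies in a subspace of dimension
\begin{equation*}
h_i=\dim(S'\cap\mathcal S_i)-\dim(S\cap\mathcal S_i).
\end{equation*}
So in a suitable basis of $S'/S$, at most $h_i$ rows of the Wronskian have a pole at $u_i$, each of order at most $T+n$. We have $\sum_i h_i\le\lambda h$, because $S$ maximizes \eqref{slope}. Comparing the zeros and poles of a nonzero coordinate of $\omega$ gives
\begin{equation*}
hD\le T\sum_{i=1}^Nh_i+O(1)\le\lambda hT+O(1).
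\end{equation*}
Since $D-\lambda T=NT/(4n)$, this is impossible for large $T$, and \eqref{zero estimate} follows.

Next we estimate singular values. Choose a basis of each $H_i$ consisting of integer vectors, and declare the resulting basis of $\mathcal X$ to be orthonormal. Let $q_i\le Q^T$ be a common denominator for the Taylor coefficients of $Y_i$ up to order $T$, and put
\begin{equation*}
\mathcal E'(x)=\mathcal E\big((q_ix_{i,k})\big),\qquad \Theta=Q^T(2L)^{NT}.
\end{equation*}
The matrix of $\mathcal E'$ has integer entries, and \eqref{zero estimate} also holds for $\mathcal E'$. Cauchy's estimate on the circles $|u-u_i|=1$, which lie in $|u|\le2L$, shows that
\begin{equation}\label{trivial bound}
\|\mathcal E'\|\le e^{o(T)}\Theta.
\end{equation}

For complex numbers $z_{i,k}$, write $\ell_z(f)=\sum_{i,k}z_{i,k}f^{(k)}(u_i)/k!$. Let $\mathcal X_0\subset\mathcal X$ consist of the arrays $x_{i,k}=z_{i,k}\varphi(u_i)/q_i$ for which $\ell_z$ kills every polynomial of degree less than $D_1$. Then
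\begin{equation*}
\dim\mathcal X_0\ge NT-D_1=\frac{NT}{4n}.
\end{equation*}
For $x\in\mathcal X_0$, the components of $\mathcal E'(x)$ are the vectors $\ell_z(u^l\varphi)$ with $l<D$. They do not change if we delete the terms of degree less than $D_1$ from the Taylor series of $u^l\varphi$ at the origin. The $j$th Taylor coefficient of $\varphi$ is $O(\varrho^{-j})$, and $\varrho\ge4L$, so the remaining terms add up to $O\big((2L)^{D_1}\varrho^{D-D_1}\big)$ on $|u|\le2L$. We also have $z_{i,k}=O(Q^T\|x\|)$. Hence
\begin{equation}\label{small bound}
\|\mathcal E'(x)\|\le e^{o(T)}\,\Theta\,\varrho^{-NT/(4n)}\|x\|\qquad(x\in\mathcal X_0).
\end{equation}

Recall that $\varphi\notin S$, so $\varphi(u_i)$ lies outside the space $\{y(u_i):y\in S\}$. Applying this to each component, and using \eqref{zero estimate}, we see that the distance from $x\in\mathcal X_0$ to $\ker\mathcal E'$ is at least $\kappa\|x\|$, with $\kappa>0$ independent of $T$. Thus $\mathcal X_0$ projects injectively to the orthogonal complement of the kernel, and \eqref{small bound} holds on its image. By the min-max principle, at least $NT/(4n)$ of the \emph{nonzero} singular values of $\mathcal E'$ are at most $e^{o(T)}\Theta\varrho^{-NT/(4n)}$.

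There are at most $nNT$ nonzero singular values, and all of them are bounded by \eqref{trivial bound}. The square of their product is a nonzero integer, since up to sign it is a coefficient of the characteristic polynomial of ${}^t\mathcal E'\mathcal E'$. Consequently
\begin{equation*}
\varrho^{N^2T^2/(16n^2)}\le e^{o(T^2)}\Theta^{nNT}=e^{o(T^2)}\left(2L\,Q^{1/N}\right)^{nN^2T^2}.
\end{equation*}
Letting $T\to\infty$ proves \eqref{window inequality}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem relations}]
The monomials of degree at most $\delta$ in the coordinates of a solution satisfy another system with property (G), so we may assume that $R$ is a linear form. Using a $\Z$-basis of $\mathcal O_K$, regard this system as one of larger rank over $\Q$. It still satisfies (G). Over $\C$ it is the direct sum of the conjugates of the old system, and we place $\varphi$ in the summand belonging to the given embedding of $K$. The kernel of $R$ is a $\Q$-subspace, whose complexification meets this summand in the hyperplane $R=0$. Write $n$ for the new rank. It now suffices to count the points $a\in\Omega\cap\Z^\nu$ for which some subspace defined over $\Q$ contains $\varphi(a)$, but does not contain every $\psi(a)$. Call these points exceptional. There are none if $\Delta$ is constant.

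After a change of variables in $\GL_\nu(\Z)$, we can assume that the leading form of $\Delta$ does not vanish at $(1,0,\dots,0)$. Outside a hypersurface in the space of $(t_2,\dots,t_\nu)$, the lines parallel to the $t_1$-axis then meet $\mathbb P^\nu\setminus U$ transversally, at smooth points. By Zariski's theorem \cite[Ch.~4, \S3]{Di}, every loop in $U(\C)$ is homotopic to a loop in any such line. The remaining lines contain $O(B^{\nu-1})$ integer points with $|a|\le B$, and we ignore them.

Fix a transversal line with integral $t_2,\dots,t_\nu$, and for large $B$ put
\begin{equation*}
\varrho=B^{1/2},\qquad Q=B^{2e},\qquad 2L=B^{1/(64n^3)},\qquad N=\lceil256n^3e\rceil.
\end{equation*}
Discard the $O(B^{1/2})$ integer points of the line which are within $\varrho$ of a complex zero of $\Delta$ on it. The line meets $\Omega$ in a bounded number of intervals. Suppose that a subinterval of length $L$ contains $N$ of the remaining exceptional points with $|a|\le B$. Take the first of them as the origin of the coordinate $u$. All hypotheses of Theorem \ref{theorem window} hold, and \eqref{window inequality} gives $B^{1/2}\le B^{1/4}B^{1/8}$, which is false. So the line carries $O(B/L)$ exceptional points with $|a|\le B$. Summing over the lines proves \eqref{almost all}, with $c=1/(64n^3)$.
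\end{proof}

We can now return to the ratio \eqref{ratio}.

\begin{theorem}\label{theorem mahler}
Fix $\delta\ge1$. There is a $c>0$ such that, for all but $O(B^{2-c})$ of the rational numbers $r\in(0,1)$ with denominator at most $B$, no nonzero integer polynomial of degree at most $\delta$ vanishes at
\begin{equation*}
\big(m(4r),\ m(4/r),\ \pi\big).
\end{equation*}
In particular, $s$ is not algebraic of degree at most $\delta$ for these $r$.
\end{theorem}

\begin{proof}
By formulas of Kurokawa--Ochiai and Rodriguez-Villegas, which are recalled in \cite[\S2]{GR}, we have $m(4r)=f(r)$ and $m(4/r)=\log(4/r)-g(r)$, where
\begin{equation*}
f(r)=4\sum_{j=0}^\infty\binom{2j}{j}^2\frac{(r/4)^{2j+1}}{2j+1},\qquad
g(r)=\sum_{j=1}^\infty\binom{2j}{j}^2\frac{(r/4)^{2j}}{2j}.
\end{equation*}
These are $G$-functions, so their minimal differential equations satisfy Galochkin's condition, by the theorem of the Chudnovskys \cite[Ch.~VI]{An1}. The same is plainly true of the systems solved by $(\log(4/r),1)$ and by the constant $\pi$. Take the direct sum of the four systems, and substitute $r=t_1/t_2$. The polynomials in Galochkin's condition have degree $O(k)$. The Taylor coefficients at $(a_1,a_2)$, of order at most $k$, of the powers of $t_1/t_2-a_1/a_2$ have denominator dividing $a_2^{2k}$. Hence the resulting system satisfies (G). Apply Theorem \ref{theorem relations} on the part of $U(\R)$ where $0<t_1<t_2$.

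Suppose that $r=a_1/a_2$ is not exceptional, and that $R(f(r),m(4/r),\pi)=0$ for a nonzero integer polynomial $R$ of degree at most $\delta$. Loops around the origin fix $f$ and $g$, and add arbitrary multiples of $2\pi i$ to the logarithm. So $R(f(r),Y,\pi)$ vanishes identically in $Y$. Taking a coefficient, we find a nonzero integer polynomial $R_1$ of degree at most $\delta$, with $R_1(f(r),\pi)=0$. The value at $r$ of every continuation of $f$ is therefore a root of $R_1(X,\pi)$, which is nonzero because $\pi$ is transcendental.

On the other hand, $f'(r)=F(r^2)$, where $F(z)={}_2F_1(\frac12,\frac12;1;z)$, and the function $F(z)+\frac1\pi F(1-z)\log(1-z)$ is holomorphic at $z=1$. Thus $j$ turns around $1$ change $f(r)$ by
\begin{equation*}
\pm2ij\int_r^1F(1-x^2)\,dx.
\end{equation*}
The integral is positive, so we obtain infinitely many values. This is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

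\section{Connections with Hodge theory}\label{section: Hodge}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Theorem \ref{theorem relations} controls relations of bounded degree, whereas the powers of a variety carry Hodge classes of every degree. In this section we bridge the gap by applying the theorem to Lie algebras.

Let $U$ be a nonempty open subset of $\mathbb A^\nu_K$, let $X\to U$ be a morphism of quasi-projective $K$-varieties, and let $Z\subset X$ be a closed subvariety, possibly empty. Shrinking $U$ removes $O(B^{\nu-1})$ integer points, so we may assume the following.
\begin{itemize}
\item The set $U$ is defined by $\Delta\ne0$, with $\Delta\in\Z[t]$.
\item The groups $V_t=H^*(X_t,Z_t;\Q)$ form an admissible, graded-polarizable variation of mixed Hodge structure, with a lattice.
\item The relative de Rham cohomology is free, and commutes with base change.
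\end{itemize}
For $a\in U(K)$, de Rham cohomology gives a $K$-structure on $V_a\otimes\C$, in which the Hodge filtration is defined over $K$. The Gauss--Manin connection has regular singularities and satisfies Galochkin's condition. For the last fact see \cite[Ch.~IV--V]{An1} in one variable, and \cite{AB}, \cite{DV} in general: connections of geometric origin and their successive extensions have finite global radius, which is equivalent to Galochkin's condition.

Let $\Gamma\subset\GL(V_a)$ be the monodromy group, and let $H$ be the identity component of its Zariski closure. A \emph{tensor construction} is a space formed from $V_a$ by duals, tensor products, exterior powers and direct sums. Given finitely many tensor constructions $\mathcal T$, almost all $a\in\Z^\nu$ have the following property.

\begin{itemize}
\item[(P)] If $v\in\mathcal T$ lies in a subspace $\Lambda\subset\mathcal T\otimes\C$ which is defined over $K$ for the de Rham structure, then $\Gamma v\subset\Lambda$.
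\end{itemize}

To see this, decompose $U(\R)$ into finitely many semialgebraic cells. On each cell, let $\varphi(t)$ be the matrix which expresses a flat basis of $V_t$ in a de Rham basis. It solves a direct sum of copies of the Gauss--Manin system, and its continuations are the matrices $\varphi\gamma$, with $\gamma\in\Gamma$. After clearing a power of $\det\varphi$, the condition $v\in\Lambda$ becomes a set of polynomial equations in the entries of $\varphi(a)$. They have coefficients in $K$, and their degrees are bounded in terms of $\mathcal T$ alone. The same equations for $\varphi(a)\gamma$ say that $\gamma v\in\Lambda$. So (P) follows from Theorem \ref{theorem relations}.

Let $M$ be the Mumford--Tate group of $V_a$. It is connected, and its stable subspaces in a tensor construction are exactly the mixed Hodge substructures. It is contained in the Mumford--Tate group $G$ of a very general fiber, transported to $a$, and $a$ is Hodge generic when $M=G$. We need three standard facts, due to Deligne in the pure case, and to Steenbrink--Zucker and Andr\'e in general (see \cite{An2}):
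\begin{enumerate}
\item[(a)] $H$ is a normal subgroup of $G$.
\item[(b)] The image of $H$ in $\GL(\gr^WV_a)$ is semisimple. In particular, $H$ has no nontrivial characters.
\item[(c)] A Hodge class in a tensor construction which is fixed by $H$ remains a Hodge class under every parallel transport.
\end{enumerate}

\begin{theorem}\label{theorem hodge}
Almost all $a\in\Z^\nu$ are Hodge generic.
\end{theorem}

\begin{proof}
Put $E=\End(V_a)$, and assume that (P) holds for all exterior powers of $E$. We first show that every $M$-stable subspace of $E$ is $H$-stable. If the subspace has dimension $j$, then its top exterior power is a Hodge substructure of rank one in $\mathcal T=\bigwedge^jE$. It is spanned by a rational vector $v\in W_{2p}\mathcal T\cap F^p$, for some $p$. The weight filtration is flat, so (P) gives $\Gamma v\subset W_{2p}\mathcal T\cap F^p$. No nonzero rational vector lies in $W_{2p-1}\mathcal T\cap F^p$. Hence $\Gamma v$ injects into the space of rational $(p,p)$-classes of $\gr^W_{2p}\mathcal T$, on which the polarization is definite. Since $\Gamma$ preserves the polarization and a lattice, $\Gamma v$ is finite. Therefore $H$ fixes $v$, and preserves the subspace.

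Let $\fh,\fm\subset E$ be the Lie algebras of $H$ and $M$, and put $\fh'=\fh\cap\fm$. By (a), $\fh$ is $M$-stable. By the previous paragraph, $\fm$ is $H$-stable. It follows that
\begin{equation}\label{bracket}
[\fm,\fh]\subset\fh'.
\end{equation}
Thus $M$ acts trivially on $\fh/\fh'$. This has two consequences.

First, $\fh'+\Q x$ is $M$-stable, and so $H$-stable, for every $x\in\fh$. Since $H$ has no characters, it acts trivially on $\fh/\fh'$. So $\fh/\fh'$ is an abelian Lie algebra.

Second, $\fh/\fh'$ is pure of weight zero, so $\fh'$ contains $\fh\cap W_{-1}E$. This intersection is the kernel of the action of $\fh$ on $\gr^WV_a$. By (b), $\fh/\fh'$ is semisimple.

We conclude that $\fh'=\fh$, and $H\subset M$. By Chevalley's theorem, $M$ is the stabilizer of a line in some tensor construction. This line is spanned by a Hodge class, which $H$ must fix. By (c), the line is stable under $G$, and therefore $G=M$.
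\end{proof}

Notice that the theorem also holds with $\mathcal O_K^\nu$ in place of $\Z^\nu$. It suffices to pull the family back by the linear map $\mathbb A^{\nu[K:\Q]}_K\to\mathbb A^\nu_K$ given by a basis of $\mathcal O_K$.

Now suppose that $X\to U$ is smooth and projective, and that $Z$ is empty. Then $H$ is semisimple. A \emph{de Rham--Betti class} on $X_a^k$ is an element of $H^{2p}_{\mathrm{dR}}(X_a^k/K)$ whose periods all lie in $(2\pi i)^p\Q$. One form of Grothendieck's period conjecture predicts that such a class is algebraic \cite[\S7.5]{An4}, \cite{BC}. These classes are not known to be Hodge classes, and the group which governs them is not known to be connected or reductive. So they require a separate argument.

\begin{theorem}\label{theorem drb}
Suppose that $X\to U$ is smooth and projective. For almost all $a\in\Z^\nu$, every de Rham--Betti class on every power of $X_a$ is fixed by $H$.
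\end{theorem}

\begin{proof}
Consider triples consisting of a $K$-vector space, a $\Q$-vector space, and an isomorphism between their complexifications. They form a neutral Tannakian category over $\Q$. In this proof $M\subset\GL(V_a)$ denotes the Tannakian group of the triple attached to $X_a$. A rational subspace of a tensor construction is $M$-stable exactly when its complexification is defined over $K$ for the de Rham structure. A de Rham--Betti class determines an $M$-stable line, and $H$ has no characters, so it is enough to prove that $H\subset M$.

Put $E=\End(V_a)$. By Jordan's theorem there is a $J\ge1$, depending only on $\dim E$, such that every finite subgroup of $\GL(E\otimes\C)$ has an abelian normal subgroup of index at most $J$. The irreducible representations of such a finite group have dimension at most $J$. Assume that (P) holds for $E$ and $E^{\otimes2J}$. Then every $M$-stable subspace of these two spaces is $H$-stable.

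In particular, $\fm$ is $H$-stable. Since the Gauss--Manin connection is regular, $\fh\otimes\C$ is the Lie algebra of its differential Galois group at $a$. This group is defined over $K$ for the de Rham structure, because the connection and the point $a$ are. So $\fh$ is $M$-stable, and \eqref{bracket} holds again with $\fh'=\fh\cap\fm$. The ideal $\fh'$ of $\fh$ has a unique complementary ideal $\fh''$, which is also $M$-stable. We have
\begin{equation*}
[\fm,\fh'']\subset\fh'\cap\fh''=0.
\end{equation*}
Therefore $M(\C)$ acts on $\fh''\otimes\C$ through a finite group.

Let $\mathcal T=(\fh'')^{\otimes J}$. The Killing form identifies $\End(\mathcal T)$ with a subspace of $E^{\otimes2J}$, compatibly with the actions of $M$ and $H$. Each nonzero $M$-invariant element spans an $H$-stable line, so it is fixed by $H$. After extending scalars, we see that $H$ commutes with the projectors in any decomposition of $\mathcal T\otimes\C$ into irreducible $M$-modules. Hence $\mathcal T\otimes\C$ is a direct sum of $H$-modules of dimension at most $J$.

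If $\fh''\ne0$, take a root vector $x\in\fh''\otimes\C$. Under the corresponding copy of $\mathfrak{sl}_2$, the vector $x^{\otimes J}$ generates an irreducible module of dimension $2J+1$. This is impossible. So $\fh''=0$, and $H\subset M$.
\end{proof}

When the monodromy group is known, these theorems become statements about algebraic cycles. We illustrate this with hypersurfaces. We leave out hyperplanes, quadrics and cubic surfaces, whose cohomology is spanned by algebraic classes.

\begin{theorem}\label{theorem hypersurfaces}
Let $n\ge1$ and $d\ge3$, with $(n,d)\ne(2,3)$, and let $\ell$ be a prime. Almost all forms of degree $d$ in $\Z[x_0,\dots,x_{n+1}]$ define a smooth hypersurface $Y$ with the following properties, where $b$ is the dimension of the primitive part of $H^n(Y,\Q)$.
\begin{enumerate}
\item All Hodge classes and all de Rham--Betti classes on $Y$ are algebraic. The same is true on $Y^k$ for every $k$ if $n$ is odd, and for every $k<b$ if $n$ is even.
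\item The Mumford--Tate conjecture holds for $Y$ at $\ell$. That is, the identity component of the Zariski closure of the image of Galois in $\GL(H^*(Y_{\overline\Q},\Q_\ell))$ is the Mumford--Tate group, extended to $\Q_\ell$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use the universal family of smooth hypersurfaces, with $K=\Q$. The cohomology of $Y$ is the sum of its primitive middle part $V_0$ and the span of the powers of the hyperplane class $\eta$. By the known monodromy of this family \cite{Be}, the group $H$ is $\operatorname{Sp}(V_0)$ when $n$ is odd, and $\operatorname{SO}(V_0)$ when $n$ is even. In the second case $b>2$.

By Theorems \ref{theorem hodge} and \ref{theorem drb}, for almost all $Y$ the classes in question are fixed by $H$. Now $H^*(Y^k,\Q)$ is a sum of spaces $V_0^{\otimes j}$ with $j\le k$, multiplied by powers of $\eta$ on the other factors. By classical invariant theory, the $H$-invariants in $V_0^{\otimes j}$ are spanned by permuted products of the tensor dual to the intersection form, provided that $j<b$ in the orthogonal case. Up to sign, that tensor is
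\begin{equation*}
[\text{diagonal}]-\frac1d\sum_{i=0}^n\eta^i\times\eta^{n-i},
\end{equation*}
which is the class of a cycle defined over $\Q$. This proves the first assertion.

By Serre's form of Hilbert's theorem \cite[\S10.6]{Se}, outside a thin set of parameters the image of Galois equals that of the arithmetic fundamental group of $U$. Its Zariski closure then contains $H$. By Cohen's theorem \cite[\S13.1]{Se}, a thin set has $O(B^{\nu-1/2}\log B)$ integer points with $|a|\le B$. So for almost all $Y$, both groups in the second assertion contain $H$. Both act on $\eta$ through a character with infinite image, while $H$ fixes $\eta$. Both lie in the group of graded algebra automorphisms of $H^*(Y)$ which preserve $V_0$ and the line through $\eta$. That group has dimension $\dim H+1$, so both are equal to its identity component.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

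\section{Conclusion}\label{section: Conclusion}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

It is worth comparing Theorem \ref{theorem relations} with Hilbert's theorem. If $\varphi$ is an algebraic function, and $\delta$ is at least its degree, then the theorem says that the minimal polynomial of $\varphi(a)$ almost always vanishes on all the branches. This is the classical statement. Theorems \ref{theorem hodge} and \ref{theorem drb} extend it to infinite monodromy groups, without using any action of the Galois group on periods.

The comparison also shows where our results stop. The exponent $c$ in Theorem \ref{theorem relations} tends to zero as $\delta$ grows. This did no harm in Section \ref{section: Hodge}, because the relations there are governed by an algebraic group, and finitely many tensors detect whether that group contains the monodromy. We have no such tool for arbitrary polynomial relations. Guillera and Rogers found the three algebraic pairs
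\begin{equation*}
(r,s)=(1,1),\qquad\left(\tfrac12,4\right),\qquad\left(\tfrac14,11\right).
\end{equation*}
Theorem \ref{theorem mahler} shows that the rational $r$ for which $s$ has any given degree have density zero. It does not exclude the possibility that $s$ is algebraic of enormous degree for many rational $r$, so we have not proved their conjecture in full. Nor does the method bear on Boyd's conjectures, which assert that relations exist.

\end{document}
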